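\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Bog}{{\operatorname{Bog}}}
\newcommand{\rr}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bA}{\mathbf A}
\newcommand{\bG}{\mathbf G}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bw}{\mathbf w}
\newcommand{\by}{\mathbf y}
\newcommand{\sU}{\mathsf U}
\newcommand{\one}{\mathbf 1}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\spe}{\operatorname{sp}}
\newcommand{\negl}{O(N^{-\infty})}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
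\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Excitation spectrum of a dense Bose gas]{Excitation spectrum of a dense Bose gas\\ in stretched-exponentially large volumes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a Bose gas of high density $\rho$ on a two- or three-dimensional torus of side $L$, with a smooth pair potential and coupling constant $1/\rho$. We prove that in every momentum sector all excitation energies up to $\rho^{1-\epsilon}$ agree, with multiplicities, with those of Bogoliubov theory up to a small relative error, provided $L\le\exp(\rho^c)$. The theorem of Derezi\'nski and Napi\'orkowski \cite{DN} gives a small error only for $L\ll\rho^{1/(3d+6)}$.
\end{abstract}
\maketitle

\section{Introduction and main results}

According to Bogoliubov \cite{Bo}, the low lying excitations of a weakly interacting Bose gas are free quasiparticles whose energy is linear in the momentum near zero. This is a prediction about large systems. Its derivations from the $N$-body Hamiltonian, however, limit the side of the box to a small power of the inverse coupling constant. We replace this power by a stretched exponential.

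Let $d\in\{2,3\}$. Throughout, $v\ne0$ is an even real Schwartz function on $\rr^d$ whose Fourier transform $\hat v(p)=\int v(x)e^{-ipx}dx$ satisfies, for some $0<\gamma\le1$,
\begin{equation}\label{ass}
v\ge0,\qquad 0\le\hat v(p)\le Ce^{-|p|^\gamma}.
\end{equation}
Gaussians are an example. Let $\Lambda=\rr^d/L\zz^d$ with $L\ge1$, let $v^L=\sum_{m\in\zz^d}v(\cdot+Lm)$, and put $\rho=N/L^d$. On $L^2_{\rm s}(\Lambda^N)$ we consider the Hamiltonian of \cite{DN},
\[
H_N=-\sum_{i=1}^N\Delta_i+\frac1\rho\sum_{i<j}v^L(x_i-x_j).
\]
Its ground state energy is $E_N$. For $p\in\frac{2\pi}L\zz^d$, we write $K_N^1(p)\le K_N^2(p)\le\dots$ for the nonzero eigenvalues of $H_N-E_N$ with total momentum $p$, repeated according to multiplicity.

Bogoliubov theory is formulated in terms of
\[
e_p=|p|\sqrt{|p|^2+2\hat v(p)},\qquad E_\Bog=-\frac12\sum_{p\ne0}\big(|p|^2+\hat v(p)-e_p\big).
\]
Let $K_\Bog^1(p)\le K_\Bog^2(p)\le\dots$ list the sums $e_{k_1}+\dots+e_{k_n}$ over all nonempty multisets of nonzero lattice momenta with $k_1+\dots+k_n=p$.

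The main theorem of \cite{DN} compares $E_N+K_N^j(p)$ with its Bogoliubov value. At excitation energy $K$ the resulting two-sided error is of order
\begin{equation}\label{old}
\rho^{-1/2}L^3(K+L^d)^{3/2}.
\end{equation}
It is small only if $L^{3d+6}\ll\rho$, that is, $L\ll\rho^{1/15}$ for $d=3$. In our result the powers of $L$ in \eqref{old} are replaced by a power of a logarithm, and the error becomes a relative one.

\begin{thm}\label{main}
Let $0<\epsilon<1$. There exist $c,C>0$, depending only on $v,d,\epsilon$, such that the following holds whenever $\rho\ge C$ and $1\le L\le\exp(\rho^c)$.
\begin{enumerate}
\item $\big|E_N-\frac12\hat v(0)(N-1)-E_\Bog\big|\le(\log N)^CL^d\rho^{-1}$.
\item For all $j$ and $p$ with $K:=\min\big(K_N^j(p),K_\Bog^j(p)\big)\le\rho^{1-\epsilon}$,
\[
\big|K_N^j(p)-K_\Bog^j(p)\big|\le(\log N)^C\Big(\frac{1+K}{\rho}\Big)^{1/2}K.
\]
\end{enumerate}
\end{thm}

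Part (2) is accurate both for a single phonon of energy of order $1/L$ and for states with of order $KL$ phonons. It yields Landau's criterion below the energy $\rho^{1-\epsilon}$, and the size of the gap.

\begin{cor}\label{coro}
Let $c_{\rm cr}=\inf_{k\in\rr^d\setminus\{0\}}e_k/|k|>0$. After decreasing $c$ and increasing $C$, we have under the assumptions of Theorem \ref{main}:
\begin{enumerate}
\item $K_N^1(p)\ge\min\big((1-\rho^{-\epsilon/3})c_{\rm cr}|p|,\ \rho^{1-\epsilon}\big)$ for all $p$.
\item The spectral gap of $H_N$ is $(1+O(\rho^{-1/3}))\min_{p\ne0}e_p$. As $\rho,L\to\infty$ it is asymptotic to $2\pi\sqrt{2\hat v(0)}/L$.
\end{enumerate}
\end{cor}

The corollary is proved in the Appendix.

\begin{remark}
\begin{enumerate}
\item A Galilean boost of the ground state has momentum $2\pi\rho L^{d-1}$ and excitation energy $4\pi^2\rho L^{d-2}$. The Bogoliubov energies at this momentum are at least $2\pi c_{\rm cr}\rho L^{d-1}$. So for $d=2$ the range $K\le\rho^{1-\epsilon}$ cannot be extended to $K\le4\pi^2\rho$, and for $d=1$ the theorem is false once $L\ge\rho$.
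\item If $\hat v\ge0$ is only of Schwartz class, the theorem holds for $L\le\rho^k$ with any fixed $k$, with $(\log N)^C$ replaced by an arbitrarily small power of $\rho$. The proof is the same, with $M=\lceil N^a\rceil$ and $a$ small in Section \ref{s2}.
\item The theorem of \cite{DN} covers every dimension and needs less regularity of $v$. We do not improve it in that generality. Nor do we reach the limit $L\to\infty$ at fixed $\rho$.
\end{enumerate}
\end{remark}

In a fixed volume the Bogoliubov spectrum was derived by Seiringer \cite{S}; see \cite{GrS,LNSS} for extensions and \cite{BPS} for higher orders. For dilute gases it is known in the Gross--Pitaevskii regime \cite{BBCS}, and in boxes exceeding the healing length by a small power of the inverse gas parameter \cite{BCS,Br}. For the present scaling, \cite{DN} is to our knowledge the strongest earlier spectral result; compare the recent accounts in \cite{DP,F}. In the thermodynamic limit the energy density is treated in \cite{GS}, and condensation of the dilute gas has been announced in \cite{O}. These two results do not describe the excitation spectrum, for which conjectures are formulated in \cite{CDZ}.

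The method of \cite{S,DN} estimates the non-quadratic part of $H_N$ by the number of excited particles, which is extensive. We work in configuration space instead. We first show that low energy states live where the smoothed density is close to $\rho$ everywhere (Sections \ref{s3} and \ref{s4}). There we construct a ground state with an error smaller than any power of $N$, which turns $H_N-E_N$ into a Dirichlet form (Section \ref{s5}). We then switch off the interaction scale by scale, moving the particles so that the ground state measure is preserved (Section \ref{s6}). This changes the metric in the Dirichlet form, and the form that remains on the ideal gas has the Bogoliubov spectrum (Section \ref{s7}).

Several ingredients are borrowed. The expansion of the logarithm of the ground state in density modes goes back to Bogoliubov and Zubarev \cite{BZ}, see also \cite{Fe}. We estimate it in $L^1$ kernel norms of the kind used in constructive field theory. The transport is Moser's \cite{Mo}; perturbative versions appear in \cite{Lu,BFG}, and the comparison of eigenvalues by transport maps appears in \cite{Mi}. Section \ref{s3} uses a localized Bakry--\'Emery computation \cite{BE}, and Lemma \ref{loc} is an Agmon estimate \cite{Ag}. No result of these papers is assumed.

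\section{Miscellanea}\label{s2}

Put $\lambda=1/\rho$ and $M=\lceil(\log N)^{2/\gamma}\rceil$. We write $a\lesssim b$ for $a\le M^Cb$. Taking $c$ small and $\rho$ large, we may assume that every fixed power of $M$ that occurs is at most $\rho^{\epsilon/200}$. A quantity is \emph{negligible}, written $\negl$, if it is $O(N^{-A})$ for every $A$, uniformly in all other parameters. Examples are $2^{-M}$ and $\sum_{|p|>M}\hat v(p)$. We fix an energy $1\le\kappa\le3\rho^{1-\epsilon}$ and set
\[
\delta_0=C_0\rho^{-\epsilon/64},\qquad\delta_*=M^{C_1}(\kappa/\rho)^{1/2},\qquad r_0=(ML)^{-1}.
\]
The large constants $C_0,C_1$ are chosen later, and the constants in $\lesssim$ do not depend on them. Note that $\rho^{-1/2}\le\delta_*\le\delta_0$.

To a configuration $X=(x_1,\dots,x_N)$ we associate the measure
\[
\eta=\lambda\sum_j\delta_{x_j}-1,\qquad\eta(h)=\int_\Lambda h\,\eta .
\]
Then $1+\eta\ge0$, $\eta(1)=0$, and
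\begin{equation}\label{pot}
\lambda\sum_{i<j}v^L(x_i-x_j)=\frac\rho2\langle\eta,v*\eta\rangle+\frac N2\hat v(0)-\frac12\sum_p\hat v(p).
\end{equation}
Functions and measures on $\Lambda$ are regarded as periodic on $\rr^d$ when convenient.

Fix a smooth, radial, nonincreasing $\vartheta$ with $\vartheta(p)=1$ for $|p|\le1$ and $\vartheta(p)=0$ for $|p|\ge2$. Let $\Pi_k$ be the Fourier multiplier $\vartheta(p/k)$. A multiplier and its convolution kernel are denoted by the same letter. If a symbol $m$ is supported in $|p|\le4k$ and $|\partial^\alpha m|\le\beta k^{-|\alpha|}$ for $|\alpha|\le d+2$, then its kernel, on $\rr^d$ or on $\Lambda$, satisfies
\begin{equation}\label{dyad}
\|m\|_1+\big\||x|\nabla m\big\|_1\le C\beta.
\end{equation}
We apply this on dyadic shells. There are at most $M$ of them between $N^{-C}$ and $N^C$.

For a nonnegative translation invariant quadratic form $\fa$ on symmetric functions, let $\spe_j(\fa,p)$ be its $j$th min-max value at total momentum $p$. We write $\fa\sim_\theta\fb$ if, uniformly in $j$ and $p$,
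\[
\min\big(\kappa,\spe_j(\fa,p)\big)\le e^\theta\min\big(\kappa,\spe_j(\fb,p)\big)+\negl,
\]
and the same holds with $\fa,\fb$ interchanged. Up to $N^C$ such relations can be composed by adding the $\theta$'s, as long as their sum is bounded. The restriction of $\fa$ to $H_0^1(\Omega)$ is denoted $\fa|\Omega$.

\section{Bounds on density}\label{s3}

In this section $t=\rho^{-\epsilon/2}$ and $R=t^{-1/4}$. The size of $L$ plays no role here.

\begin{prop}\label{apriori}
If $h$ is smooth and real with $\|h\|_1+\|h\|_{C^2}\le1$, then
\[
H_N-E_N\ge t\rho\big(\eta(h)-Ct^{1/32}\big).
\]
\end{prop}

This follows by applying the Hellmann--Feynman formula to $H_N-s\rho\,\eta(h)$, $0\le s\le t$, together with the next lemma.

\begin{lemma}
Let $W$ be smooth and real with $\|W\|_{C^2}\le t$. Let $\Psi>0$ be the normalized ground state of $H_N^W=H_N+\sum_jW(x_j)$, and let $\rho\bar n$ be its one-particle density. Then $\|\bar n-1\|_\infty\le Ct^{1/32}$.
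\end{lemma}

\begin{proof}
By Perron--Frobenius, bosonic ground states are also ground states without the symmetry constraint. Let $\EE$ be the expectation in $\Psi^2$, and put $[F]=\lambda N\,\EE F$ and $b=-\nabla_1\log\Psi$. For a vector field $Z$,
\begin{equation}\label{ibp}
\EE\dv_1Z=2\,\EE\, b\cdot Z.
\end{equation}
Fix $x_0$, and let $\chi=\varphi^2$ be the periodization of $\langle(x-x_0)/R\rangle^{-4}$. Then
\[
\textstyle\int_\Lambda\chi=CR^d,\qquad|\partial^\alpha\chi|\le C_\alpha R^{-|\alpha|}\chi,\qquad\chi(x+z)\le C\langle z\rangle^4\chi(x).
\]
Inside $[\,\cdot\,]$, $\chi$ means $\chi(x_1)$, so $[\chi]=\int\chi\bar n$. Put $w=\langle x\rangle^{-20}$ and $\nu=w*(1+\eta)$.

\emph{Step 1: removing a particle.} With the same coupling $\lambda$ in $H_{N-1}^W$,
\begin{equation}\label{split}
H_N^W=H_{N-1}^W-\Delta_1+W(x_1)+\hat v(0)+v*\eta(x_1)-\lambda v^L(0).
\end{equation}
Adding a particle in the constant state shows that the ground state energies satisfy $E_N^W\le E_{N-1}^W+\hat v(0)+t$. Hence $H_N^W-E_N^W\ge-\Delta_1+v*\eta(x_1)-Ct$. In the vector $\varphi(x_1)\Psi$ the left side has expectation $\EE|\nabla\varphi(x_1)|^2$. Therefore
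\begin{equation}\label{remove}
\tfrac12[\chi|b|^2]+\EE\int\chi\,(1+\eta)\,v*\eta\le CR^{-2}[\chi].
\end{equation}
Since $v\ge0$ and $v(0)>0$, a partition into small cubes gives
\[
\EE\int\chi\nu^2\le C\,\EE\int\chi\,(1+\eta)\,v*(1+\eta)\le C[\chi].
\]
Also $[\chi]\le C\,\EE\int\chi\nu$. By the Schwarz inequality,
\begin{equation}\label{mass}
[\chi]+\EE\int\chi\nu^2\le CR^d.
\end{equation}

\emph{Step 2: replacing a particle.} As $\hat v\ge0$, we have $\EE\,v*\eta(x_1)\ge0$. So \eqref{split} gives $\langle\Psi,H_{N-1}^W\Psi\rangle\le E_N^W-\hat v(0)+Ct$. Take as a trial state the reduced state of particles $2,\dots,N$, with particle $1$ in the orbital $\varphi/\|\varphi\|$. This yields $\int\chi\,v*(\bar n-1)\ge-CR^{d-2}$. Inserting this in \eqref{remove},
\[
\tfrac12[\chi|b|^2]+\EE\int\chi\,\eta\,v*\eta\le CR^{d-2}.
\]
The integral differs from $\langle\varphi\eta,v*(\varphi\eta)\rangle$ by $\frac12\iint(\varphi(x)-\varphi(y))^2v(x-y)\eta(dx)\eta(dy)$, which is at most $CR^{-2}\int\chi(1+\nu)^2$ in modulus. Moreover,
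\[
\|v*(\varphi\eta)\|_2^2\le\hat v(0)\langle\varphi\eta,v*(\varphi\eta)\rangle,\qquad|v*(\varphi\eta)-\varphi\,v*\eta|\le CR^{-1}\varphi(1+\nu).
\]
With \eqref{mass} we obtain
\begin{equation}\label{E1}
[\chi|b|^2]+\EE\int\chi|v*\eta|^2\le CR^{d-2}.
\end{equation}

\emph{Step 3: local fluctuations.} Let $J$ be the kernel of $(1-\Delta)^{-4}$ on $\rr^d$. We claim that
\begin{equation}\label{E2}
\EE\int\chi|J*\eta|^2\le CR^{d-2}.
\end{equation}
The Fourier transform of $J-v/\hat v(0)$ is smooth and vanishes at $0$. Hence $J-v/\hat v(0)=\dv F$, where $|\partial^\alpha F|\le Cw$ for $|\alpha|\le2$. Put
\[
y=(\dv F)*\eta,\qquad g=w*|v*\eta|,\qquad\tau(x)=\lambda\sum_jw^L(x-x_j)|\nabla_j\log\Psi|^2 .
\]
Since $w\le Cw*v$, we have $|y|\le C\nu\le C(1+g)$. For fixed $x$, integration by parts in each $x_j$ gives
\[
\EE\,y\tanh y\le C\lambda\,\EE\nu+C\,\EE|\tanh y|(1+g)^{1/2}\tau^{1/2}.
\]
Use $\tanh^2y\le y\tanh y$ and $g\tanh^2y\le\tanh^2y+g^2$. We get $\EE\,y\tanh y\le C\,\EE(\lambda\nu+\tau+g^2)$. Distinguishing $g\le1$ and $g>1$ shows $y^2\le C(y\tanh y+g^2)$. Integration against $\chi$, with \eqref{mass} and \eqref{E1}, proves \eqref{E2}.

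\emph{Step 4: a gradient estimate.} Let $\cV$ be the total potential in $H_N^W$. Differentiating the Schr\"odinger equation for $\log\Psi$ gives
\[
(-\Delta-2\nabla\log\Psi\cdot\nabla)b=\nabla_1\cV .
\]
Multiply by $\chi b$, integrate by parts, drop the nonnegative terms $\chi|\nabla_jb|^2$ with $j\ne1$, and use \eqref{ibp}:
\begin{equation}\label{boch}
[\chi|\nabla_1b|^2]\le CR^{-2}[\chi|b|^2]+[\dv_1(\chi\nabla_1\cV)].
\end{equation}
The last term equals $\EE\int\eta\dv(\chi\nabla v*\eta)+O(tR^d)$. The symmetrized kernel of this quadratic expression is $\varphi(x)\Delta v(x-y)\varphi(y)+\mathcal R(x,y)$, where
\[
\mathcal R=\tfrac12(\varphi(x)-\varphi(y))^2\Delta v(x-y)+\tfrac12(\nabla\chi(x)-\nabla\chi(y))\cdot\nabla v(x-y).
\]
The first kernel is negative semidefinite. Every derivative of $\mathcal R$ is bounded by $CR^{-2}\chi(x)w(x-y)$. Writing $\eta=(1-\Delta)^4J*\eta$ in both variables, we find
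\[
\Big|\iint\mathcal R\,\eta\,\eta\Big|\le CR^{-2}\int\chi|J*\eta|^2 .
\]
By \eqref{E1} and \eqref{E2}, the right side of \eqref{boch} is therefore at most $CR^{d-4}$. Next, \eqref{ibp} with $Z=\chi|b|^2b$ gives $[\chi|b|^4]\le C[\chi|\nabla_1b|^2]+CR^{-4}[\chi]$. Since $\nabla\bar n(x)=-2\bar n(x)\EE(b\,|\,x_1=x)$, Jensen's inequality yields
\[
\int\chi|\nabla\bar n^{1/4}|^4\le CR^{d-4}.
\]

\emph{Step 5: conclusion.} Let $B\subset\rr^d$ be the ball of radius $2\sqrt R$ around $x_0$. By Morrey's inequality and $d\le3$, the oscillation of $\bar n^{1/4}$ on $B$ is at most $CR^{(d-4)/8}\le CR^{-1/8}$. By \eqref{E1} there is a point within distance $\sqrt R$ of $x_0$ at which $|v*(\bar n-1)|\le CR^{(d-4)/4}$. The part of this convolution coming from outside $B$ is $O(R^{-1})$, by \eqref{mass} and the decay of $v$. As $v\ge0$, some point of $B$ has $\bar n=1+O(R^{-1/4})$. Thus $\bar n(x_0)=1+O(R^{-1/8})$.
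\end{proof}

\section{Small field region}\label{s4}

Let $\omega(k)=k^{1/2}(1+k)^5$. For $r_0\le r\le1$ define
\[
\fm_r(X)=\sup_{k\ge r}\frac{\|\Pi_k\eta\|_\infty}{\omega(k)},\qquad\Omega_r(\delta)=\{X:\ \fm_r(X)<\delta\}.
\]
Thus $\fm_r=\sup_{h\in\cH_r}\eta(h)$, where $\cH_r$ consists of the functions $h=\pm\Pi_k(x-\cdot)/\omega(k)$ with $x\in\Lambda$ and $k\ge r$. The function $\fm_r$ is invariant under permutations and translations. It is bounded by $N^C$, and it is $N^C$-Lipschitz in $X$ and in $\log r$.

For $h\in\cH_r$ and $X\in\Omega_r(\delta)$ we have
\begin{equation}\label{hb}
\|h\|_1\le\frac C{\omega(k)},\qquad\|\nabla h\|_\infty\le C,\qquad\int(1+\eta)|\nabla h|\le C(1+\delta).
\end{equation}
For the last bound, test $1+\eta$ with a nonnegative Schwartz function that is positive on the unit cube and has Fourier support in $|p|\le1$. This shows that every unit cube has mass at most $C(1+\delta)$. Before periodization, the suprema of $|\nabla h|$ over unit cubes sum to at most $C(k+k^{d+1})/\omega(k)\le C$.

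\begin{lemma}\label{loc}
Let $\delta\ge\rho^{-1/2}$. Let $\fa(f)=\int(\overline{\nabla f}\cdot\bQ\nabla f+\cV|f|^2)d\mu$ be nonnegative on $H_0^1(\Omega_r(\delta))$. Here $\bQ>0$, $\cV$ and the positive density of $\mu$ are smooth, and the form is invariant under permutations and translations. Suppose that for all $h\in\cH_r$:
\begin{enumerate}
\item[(a)] $\nabla\eta(h)\cdot\bQ\nabla\eta(h)\le\sigma^2$ on $\Omega_r(\delta)$, where $\sigma\le N^C$;
\item[(b)] $\fa(f)\ge\kappa'\|f\|^2$ if $f$ vanishes where $\eta(h)<\delta/4$.
\end{enumerate}
If $\kappa'\ge2\kappa+M^3\sigma^2\delta^{-2}$, then $\fa|\Omega_r(\delta)\sim_0\fa|\Omega_r(\delta')$ for $\delta/2\le\delta'\le\delta$.
\end{lemma}

\begin{proof}
Let $A$ be the operator of $\fa|\Omega_r(\delta)$, and $P=\one_{[0,\kappa]}(A)$. For $f\in\operatorname{Ran}P$ and a real symmetric Lipschitz function $\xi$,
\begin{equation}\label{ims}
\fa(\xi f)=\operatorname{Re}\langle\xi f,\xi Af\rangle+\int\nabla\xi\cdot\bQ\nabla\xi\,|f|^2d\mu .
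\end{equation}
Choose cutoffs $0\le\xi_0,\dots,\xi_M\le1$ that are functions of $\eta(h)$, vanish for $\eta(h)\le\delta/4$ and equal $1$ for $\eta(h)\ge5\delta/16$. We arrange that $\xi_i=1$ on the support of $\xi_{i+1}$, and that all slopes are at most $CM/\delta$. Since $Af\in\operatorname{Ran}P$, \eqref{ims} gives
\[
(\kappa'-\kappa)\|\xi_{i+1}P\|^2\le CM^2\sigma^2\delta^{-2}\|\xi_iP\|^2.
\]
Hence $\|\xi_MP\|\le2^{-M}$.

The set $\{\fm_r\ge3\delta/8\}$ is covered by $N^C$ sets $\{\eta(h)\ge5\delta/16\}$. Indeed, $|\eta(h)|\le N^{-1}$ when $k\ge N^2$, and for smaller $k$ we can use a net in $(x,k)$. Therefore $\|\one_{\{\fm_r\ge3\delta/8\}}P\|$ is negligible.

Now let $\xi$ be a function of $\fm_r$ with slope at most $C/\delta$, equal to $1$ below $3\delta/8$ and to $0$ above $7\delta/16$. For normalized $f\in\operatorname{Ran}P$, \eqref{ims} gives $\fa(\xi f)=\fa(f)+\negl$, and $\|\xi f\|=1+\negl$. Multiplication by $\xi$ preserves the momentum, so the min-max principle gives one inequality. The other is domain monotonicity.
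\end{proof}

\begin{lemma}\label{locH}
If $C_0$ is large enough, then $H_N-E_N\sim_0(H_N-E_N)|\Omega_1(\delta_0)$.
\end{lemma}

\begin{proof}
The functions in $\cH_1$ are bounded in $L^1\cap C^2$. For $\delta\ge\delta_0$, Proposition \ref{apriori} gives (b) with $\kappa'=\rho^{1-\epsilon/2}\delta/C$. By \eqref{hb}, (a) holds with $\sigma^2=C\lambda(1+\delta)$. Apply Lemma \ref{loc} $O(\log N)$ times, starting from $\Omega_1(N^C)=\Lambda^N$.
\end{proof}

\section{Approximate ground state}\label{s5}

For $r_0\le r\le1$ put
\[
\hat v_r(p)=r^2\vartheta\Big(\frac p{Mr}\Big)\hat v(p),\qquad e_r(p)=|p|\sqrt{|p|^2+2\hat v_r(p)}.
\]
A dot denotes $r\partial_r$. We have $\hat v_r\le\hat v_1$, and $\hat v_{r_0}$ vanishes at all nonzero lattice points. Furthermore,
\begin{equation}\label{symb}
|\partial^\alpha\hat v_r|\le C_\alpha r^2(r+|p|)^{-|\alpha|},\qquad e_r(p)\asymp|p|(|p|+r).
\end{equation}
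The first bound also holds for the first two dot derivatives of $\hat v_r$. By \eqref{dyad}, the part of $e^{-te_r}$ on the shell $|p|\sim k$ has $L^1$ norm at most $Ce^{-tk(k+r)/C}$. For $|p|\ge2M$ it is the heat semigroup. Summing over the shells $k\ge1/L$ gives, on $\Lambda$,
\begin{equation}\label{semi}
\sup_{t\ge0}\|e^{-te_r}\|_1\lesssim1,\qquad\int_0^\infty\|\nabla e^{-te_r}\|_1\,dt\lesssim r^{-1}.
\end{equation}

\subsection*{Polynomials in the density}
A \emph{kernel} of degree $n$ is a real, symmetric, translation invariant trigonometric polynomial $F$ on $\Lambda^n$. Its variables are called \emph{legs}. We identify it with the function $\int F\,\eta^{\otimes n}$ of $X$, and write $F'(x)$, $F''(x,y)$ for the derivatives of this function with respect to $\eta$. We write $F\equiv G$ if the kernels differ by a constant in each degree. Constant kernels of positive degree vanish on configurations, and kernels of degree $0$ or $1$ are constant.

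Since $\nabla_jF=\lambda\nabla F'(x_j)$, derivatives on $\Lambda^N$ are given by
\begin{align*}
\Delta F&=\cD F:=\int\eta\,\Delta F'+\lambda\int(1+\eta)\,\nabla_x\cdot\nabla_yF''\big|_{x=y},\\
\rho\,\nabla F\cdot\nabla G&=\Gamma(F,G):=\int(1+\eta)\nabla F'\cdot\nabla G'.
\end{align*}
These formulas hold for every $\lambda$ and every number of particles. A polynomial in finitely many Fourier coefficients of $\eta$ is determined by its values on such configurations. Identities derived by the Leibniz rule are therefore identities of kernels, coefficientwise in $\lambda$.

Define
\begin{align*}
\|F\|_0&=\sup_{t_1,\dots,t_n\ge0}\int\big|(e^{-t_1e_r}\otimes\dots\otimes e^{-t_ne_r})F\big|\,dx_2\cdots dx_n,\\
\|F\|_a&=\max_{i_1,\dots,i_a}\|\nabla_{i_1}\cdots\nabla_{i_a}F\|_0 ,
\end{align*}
where the gradients act on legs. The supremum makes the semigroup a contraction in each leg, which avoids a loss exponential in $n$ at every step. Symmetrization does not increase these seminorms. For a polynomial in $\lambda$ we set $\|\sum\lambda^lF_l\|_a=\sum r^{-dl}\|F_l\|_a$.

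Let $\cE$ multiply the Fourier coefficients of a kernel by $\sum_ie_r(p_i)$. Let $\cE^{-1}$ be its inverse, extended by $0$ on constants.

A \emph{contraction} is formed from a bounded number of kernels as follows. A bounded number of their legs are differentiated and glued to vertices, so that the resulting graph is connected. Each vertex is either integrated out or becomes a new leg. Each loop of the graph carries a factor $\lambda$. For example, $\Gamma(F,G)$ and the second term of $\cD F$ are sums of contractions.

\begin{lemma}\label{alg}
Put $k_r=20M^2r$. For kernels of degree at most $CM$ with Fourier support in $\sum|p_i|\le k_r$,
\[
\|\cE^{-1}F\|_{a+1}\lesssim r^{-1}\|F\|_a,\qquad\|F\|_{a+1}\lesssim r\|F\|_a .
\]
The norm $\|\cdot\|_0$ of a contraction of positive degree is $\lesssim$ the product of the norms $\|\cdot\|_0$ of its differentiated kernels.
\end{lemma}

\begin{proof}
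Write $\nabla_i\cE^{-1}=\int_0^\infty\nabla_ie^{-t\cE}dt$. On the legs other than $i$ the semigroup is a contraction, and on leg $i$ we use \eqref{semi}. The second bound is Bernstein's inequality.

In a contraction, the semigroups on the untouched legs commute with the gluing. By translation invariance, the $L^1$ norm of two kernels glued along one leg is at most the product of their norms. Closing a loop costs $Ck_r^d\lesssim r^d$ by Bernstein's inequality, as $k_rL\ge1$. This is compensated by the weight of $\lambda$. Integrating out a vertex costs nothing. Each of the boundedly many new legs costs $M^C$ by \eqref{semi}.
\end{proof}

\subsection*{Formal solutions}
A term $\lambda^lF$ of degree $n\ge2$ is given the \emph{grade} $m=n-2+3l$. Let $V=\frac12\langle\eta,v_r*\eta\rangle$. We look for series $U=\sum_{m\ge0}U_m$ and $S=\sum_{m\ge0}S_m$, ordered by grade and with kernels of mean zero, such that
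\begin{equation}\label{HJ}
\cD U-\Gamma(U,U)+V\equiv0,\qquad\cL S\equiv\dot U,\qquad\cL:=-\cD+2\Gamma(U,\cdot).
\end{equation}
The first equation says that $e^{-\rho U}$ is an eigenfunction for the potential $\rho V$. In grade $0$ it is solved by
\begin{equation}\label{U0}
U_0=\tfrac12\langle\eta,u*\eta\rangle,\qquad u(p)=\frac{e_r(p)-|p|^2}{2|p|^2}=\frac{\hat v_r(p)}{e_r(p)+|p|^2}\quad(p\ne0).
\end{equation}
With this choice the grade preserving part of $\cL$ is $\cE$, and the rest of $\cL$ raises the grade. Thus \eqref{HJ} determines $U_m$ and $S_m$ recursively. In particular,
\begin{equation}\label{S0}
S_0=\tfrac12\langle\eta,s*\eta\rangle,\qquad|p|^2s(p)=\frac{\dot e_r(p)}{4e_r(p)}.
\end{equation}

By induction, $U_m$ and $S_m$ have Fourier support in $\sum|p_i|\le4Mr\max(1,2m)$. Indeed, gluing never increases the total of the $|p_i|$. Gluing a quadratic kernel without creating a new leg acts as a multiplier.

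\begin{lemma}\label{series}
For $m\le M$,
\[
\|U_m\|_1+\|\dot U_m\|_1+\|\ddot U_m\|_1\le rM^{C(m+1)},\qquad\|S_m\|_2\le M^{C(m+1)}.
\]
\end{lemma}

\begin{proof}
Let $a_m=r^{-1}\|U_m\|_1$. By \eqref{dyad}, \eqref{symb} and \eqref{U0}, $a_0\lesssim1$. For $m\ge1$, the first equation in \eqref{HJ} expresses $\cE U_m$ by contractions of earlier terms, each carrying a gradient. Lemma \ref{alg} gives
\[
a_m\lesssim\sum_{i<m}a_i+\sum_{\substack{i,j<m\\ m-1\le i+j\le m}}a_ia_j .
\]
If $Q$ is a sufficiently large power of $M$, induction gives $a_0\le Q$ and $a_m\le Q^{10m-3}$. Differentiating \eqref{HJ}, we get $\cL\dot U\equiv\dot V$ and $\cL\ddot U\equiv\ddot V-2\Gamma(\dot U,\dot U)$. Since $\|\dot V\|_0+\|\ddot V\|_0\lesssim r^2$, these linear recursions give the bounds on $\dot U$ and $\ddot U$ in the same way.

For $S$ we use the equation $\cL^2S\equiv\dot V$. Put $\sU=\rho U$, so that $\cL=-\Delta+2\nabla\sU\cdot\nabla$ on $\Lambda^N$. By \eqref{HJ}, $\cL\nabla\sU=\nabla(|\nabla\sU|^2-\Delta\sU)=\rho\nabla V$. The Leibniz rule then gives
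\begin{equation}\label{L2}
\begin{split}
\cL^2F={}&\Delta^2F-4\nabla\sU\cdot\nabla\Delta F+4\nabla\sU\cdot(\nabla^2F)\nabla\sU\\
&-4\operatorname{tr}(\nabla^2\sU\,\nabla^2F)+2\Gamma(V,F).
\end{split}
\end{equation}
Expand the first four terms in legs. Each differentiated leg gives a factor $\lambda$, and each vertex and each $\sU$ a factor $\lambda^{-1}$. So the power of $\lambda$ is the number of loops, and in each grade we obtain at most $M^C$ contractions. Each has four gradients, with at least two on $F$ and at least one on each $U$.

In the last term, $\nabla v_r$ is odd and has integral zero, so
\[
2\Gamma(V,F)=\iint\nabla v_r(x-y)\cdot\big(\nabla F'(x)-\nabla F'(y)\big)(1+\eta)(dx)(1+\eta)(dy).
\]
Writing the difference as an integral of $\nabla^2F'$ along the segment, we see that this has norm $\lesssim\||x|\nabla v_r\|_1\|F\|_2\lesssim r^2\|F\|_2$.

Consequently, the part of $\cL^2$ that raises the grade by $i$ is bounded by $r^2M^{C(i+1)}$ from $\|\cdot\|_2$ to $\|\cdot\|_0$, modulo constants. The grade preserving part is $\cE^2$, and $\|\cE^{-2}F\|_2\lesssim r^{-2}\|F\|_0$. Thus $\|S_0\|_2\lesssim1$ and $\|S_m\|_2\le\sum_{i<m}M^{C(m-i)}\|S_i\|_2$, which proves the claim.
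\end{proof}

\subsection*{Truncation}
From now on $U$ and $S$ denote the sums over $m\le M$. The function $\sU=\sU_r=\rho U$ and the operator $\cL$ are defined with this $U$. For $r=r_0$ we have $U=0$.

\begin{prop}\label{gs}
Let $\rho^{-1/2}\le\delta\le\delta_0$. On $\Omega_r(\delta)$,
\begin{gather}
\|\nabla U'\|_\infty\lesssim\delta r^{3/2},\qquad\|\nabla(U-U_0)'\|_\infty\lesssim\delta^2r^2,\label{Ub}\\
\|\nabla^2S'\|_\infty+\|\nabla_x\nabla_y(S-S_0)''\|_{L^2\to L^2}\lesssim\delta r^{1/2},\label{Sb}\\
\cD U-\Gamma(U,U)+V=c_r+\negl,\qquad\cL S-\dot U=c_r'+\negl,\label{res}
\end{gather}
with constants $c_r,c_r'$ independent of $X$. The functions $U,\dot U,\ddot U,S$ and their derivatives in $X$ up to order three are bounded there by $N^C$. Finally,
\begin{equation}\label{c1}
\rho c_1=\tfrac12\sum_{p\ne0}\big(e_1(p)-|p|^2\big)+O(M^CL^d/\rho).
\end{equation}
\end{prop}

\begin{proof}
In every kernel we may replace $\eta$ by $\Pi_{k_r}\eta$, which is bounded by $\beta=M^C\delta r^{1/2}$. Also $\lambda r^d\le\beta^2$. A term $\lambda^lF$ of degree $n$ with $a$ legs left free is thus bounded by its norm times $n^a\beta^{n-a+2l}$; for $a=2$ we use the Schur test. Since $n-2+2l\ge2m/3$, Lemma \ref{series} shows that all sums over $m$ converge geometrically. The lowest terms give \eqref{Ub} and \eqref{Sb}.

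By the Poincar\'e inequality, the $L^1$ norm of a kernel of mean zero is at most $N^C$ times that of its gradient. With Bernstein's inequality this gives the bounds by $N^C$. The nonconstant terms on the left sides in \eqref{res} have grade $m>M$. They are bounded by $N^C\sum_{m>M}(M^C\delta^{2/3})^m$, which is negligible.

The constant $c_1$ is the integral of $\lambda\nabla_x\cdot\nabla_yU''|_{x=y}$ over $\Lambda$, taken for the terms of degree $2$. The term $U_0$ contributes $\lambda\sum|p|^2u(p)$. The others contain a further factor $\lambda$ and contribute $O(M^C\lambda^2L^d)$.
\end{proof}

\section{Interpolating Hamiltonians}\label{s6}

Let $\mathsf P$ be the multiplier $p\otimes p/|p|^2$ on vector fields, set to $0$ at $p=0$. Define the nonnegative multipliers
\[
A=\big(\sqrt{e_1/e_r}-1\big)\mathsf P,\qquad G=2A+A^2=(e_1/e_r-1)\mathsf P .
\]
They are supported in $|p|\le2M$. On the shell $|p|\sim k$, the symbol of $A$ satisfies the hypothesis of \eqref{dyad} with $\beta\lesssim(k+r)^{-1/2}$. Hence
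\begin{equation}\label{Ab}
\|A\|_{L^2\to L^2}+\big\||x|\nabla A\big\|_1\lesssim r^{-1/2}.
\end{equation}
Also $e_1/e_r-1\le C/|p|$, so the kernel of $G$ satisfies $\|G\|_\infty\lesssim1$.

For a configuration $X$ and a vector field $\bw$ on $\Lambda$, put $\iota\bw=\sqrt\lambda\,(\bw(x_j))_{j\le N}$. Then $\iota^*\iota$ is multiplication by $1+\eta$. We introduce the $dN\times dN$ matrices
\[
\bA_r=1+\iota A\iota^*\ge1,\qquad\bG_r=1+\iota G\iota^*\ge1,
\]
and, on symmetric functions in $L^2(\mu_r)$ with $d\mu_r=e^{-2\sU_r}dX$, the forms
\[
\fa_r(f)=\int|\bA_r\nabla f|^2d\mu_r,\qquad\fg(f)=\int\overline{\nabla f}\cdot\bG_{r_0}\nabla f\,dX.
\]
Note that $\bA_1=1$ and $d\mu_{r_0}=dX$.

If $\bw$ has Fourier support in $|p|\le k$, where $k\ge r$, then on $\Omega_r(\delta)$
\begin{equation}\label{samp}
\Big|\int\eta|\bw|^2\Big|\le\delta\,\omega(2k)\|\bw\|_2^2 .
\end{equation}
Let $\delta\le\delta_0$. Then $\|\iota K\iota^*\|\le2\|K\|_{L^2\to L^2}$ for every operator $K$ whose kernel has Fourier support in $|p|\le M^3$ in both variables. Moreover $\bA_r^2=\bG_r+\iota A\eta A\iota^*$ and $A^2\le G$, so \eqref{samp} implies
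\begin{equation}\label{AG}
(1-M^C\delta)\bG_r\le\bA_r^2\le(1+M^C\delta)\bG_r\quad\text{on }\Omega_r(\delta).
\end{equation}

\begin{lemma}\label{locr}
If $C_1$ is large enough, then
\[
\fa_r|\Omega_r(\delta_0)\sim_0\fa_r|\Omega_r(\delta_*)\sim_0\fa_r|\Omega_r(\delta_*/2),\qquad\fg\sim_0\fg|\Omega_{r_0}(\delta_*).
\]
\end{lemma}

\begin{proof}
We verify the assumptions of Lemma \ref{loc}, for $\fa_r$ when $\delta_*\le\delta\le\delta_0$ and for $\fg$ when $\delta\ge\delta_*$. By \eqref{AG} we may use $\bG_r$ in both cases. Let $h\in\cH_r$ have scale $k$. Since $\nabla\eta(h)=\sqrt\lambda\,\iota\nabla h$, the bounds \eqref{hb} and $\|G\|_\infty\lesssim1$ give (a) with $\sigma^2\lesssim\lambda(1+\delta)^2$.

For (b), define $\psi$ by $\hat\psi=\hat h/e_r$ for $p\ne0$ and $\hat\psi(0)=0$. By \eqref{semi} and \eqref{hb}, $\|\nabla\psi\|_1\lesssim(r\omega(k))^{-1}$. By \eqref{U0},
\[
\cL\eta(\psi)=\eta(h)+2\int\eta\,\nabla\psi\cdot\nabla U'+2\int\nabla\psi\cdot\nabla(U-U_0)'.
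\]
For $r=r_0$ both integrals vanish. Otherwise, replace $\eta$ in the first one by $\Pi_{2k+k_r}\eta$, which is $\lesssim\delta\omega(k)$. By \eqref{Ub} and $\omega(k)\ge r^{1/2}$, both integrals are $\lesssim\delta^2$. So $\cL\eta(\psi)\ge\delta/8$ wherever $\eta(h)\ge\delta/4$ in $\Omega_r(\delta)$. For $f$ supported there, integration by parts gives
\begin{equation}\label{lyap}
\frac\delta8\|f\|^2\le2\sqrt\lambda\int|f|\,|\iota\nabla\psi\cdot\nabla f|\,d\mu_r .
\end{equation}

Write $\nabla\psi=(1+G)\bw$, so that $\hat\bw=ip\hat h/e_1$. For any vector $\zeta$, the Schwarz inequality gives
\[
|\iota\nabla\psi\cdot\zeta|^2\le\big(|\iota\bw|^2+\langle\bw,G\bw\rangle\big)\,\bar\zeta\cdot\bG_r\zeta .
\]
As $e_1\ge|p|/C$, \eqref{samp} yields $|\iota\bw|^2\le C(1+\delta\omega(4k))k^d\omega(k)^{-2}\le C(1+\delta)$. Since $d\ge2$,
\[
\langle\bw,G\bw\rangle\le\frac C{\omega(k)^2L^d}\sum_{0<|p|\le2k}\frac1{|p|}\le\frac{Ck^{d-1}}{\omega(k)^2}\le C.
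\]
Thus \eqref{lyap} gives (b) with $\kappa'=\rho\delta^2/(C(1+\delta))$. For $\delta\ge\delta_*$ and large $C_1$ this exceeds $2\kappa+M^3\sigma^2\delta^{-2}$. Apply Lemma \ref{loc} $O(\log N)$ times.
\end{proof}

We now move the particles along the vector field $Y=-2\rho\nabla S$ on $\Lambda^N$. Its components are $Y_j=\by(x_j)$, where $\by=-2\nabla S'$. Its Jacobian matrix $DY$ is symmetric.

\begin{lemma}\label{metric}
On $\Omega_r(\delta_*)$ we have, in the operator norm,
\[
\|\dot\bA_r+Y\cdot\nabla\bA_r-\bA_r\,DY\|\lesssim\delta_* .
\]
\end{lemma}

\begin{proof}
The matrix $DY$ is the sum of the block diagonal matrix with blocks $-2\nabla^2S'(x_j)$ and of $-2\iota(\nabla_x\nabla_yS'')\iota^*$. By \eqref{S0} and \eqref{Sb},
\[
DY=\iota m\iota^*+Z,\qquad m=-\frac{\dot e_r}{2e_r}\mathsf P,\qquad\|Z\|\lesssim\delta_*r^{1/2}.
\]
The multiplier $m$ is bounded and supported in $|p|\le2Mr$, and $(1+A)m=\dot A$. Hence
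\[
\bA_r\,DY-\dot\bA_r=\iota A\eta m\iota^*+\bA_rZ.
\]
The last term is $\lesssim\delta_*$ by \eqref{Ab}. In the first, split $A$ into the part $|p|\le2r$ and dyadic shells $|p|\sim k$ with $r\le k\le2M$. A piece of scale $k$ has norm $\lesssim k^{-1/2}$. Next to it, $\eta$ can be replaced by $\Pi_{CMk}\eta$, which is $\lesssim\delta_*k^{1/2}$. So the first term is also $\lesssim\delta_*$.

Finally, $Y\cdot\nabla\bA_r=\iota K\iota^*$ with $K(x,y)=(\by(x)-\by(y))\cdot\nabla A(x-y)$. The Schur test, \eqref{Sb} and \eqref{Ab} give $\|K\|\le C\|\nabla\by\|_\infty\||x|\nabla A\|_1\lesssim\delta_*$.
\end{proof}

\begin{prop}\label{transport}
We have $\fa_1|\Omega_1(\delta_0)\sim_\theta\fg$ with $\theta\lesssim\delta_*$.
\end{prop}

\begin{proof}
Let $r$ and $r'=re^\tau$ lie in $[r_0,1]$, with $|\tau|\le N^{-C_2}$ and $C_2$ large. On $\Omega_r(\delta_*/2)$ define $\Theta(X)=X+\tau Y(X)$. This map commutes with permutations and translations.

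By the Lipschitz bounds on $\fm_r$, all points and parameters between $(X,r)$ and $(\Theta X,r')$ remain in the small field regions with $\delta=\delta_*$. There the derivatives used below are bounded by $N^C$. In particular, $\Theta$ maps into $\Omega_{r'}(\delta_*)$. It is also injective: two points with the same image are joined by a short segment in $\Omega_r(\delta_*)$, on which $|\tau|\,\|DY\|<1/2$.

Taylor's formula gives
\begin{align*}
\log\frac{e^{-2\sU_{r'}(\Theta X)}\det D\Theta(X)}{e^{-2\sU_r(X)}}&=\tau\big(\dv Y-2Y\cdot\nabla\sU_r-2\dot\sU_r\big)+O(\tau^2N^C)\\
&=2\tau\rho(\cL S-\dot U)+O(\tau^2N^C).
\end{align*}
By \eqref{res}, this is a constant plus $O(|\tau|\delta_*)$. Likewise, Lemma \ref{metric} gives
\[
\|\bA_{r'}(\Theta X)-\bA_r(X)D\Theta(X)\|\lesssim|\tau|\delta_* .
\]
Let $f\in C_c^\infty(\Omega_r(\delta_*/2))$ and $\tilde f=f\circ\Theta^{-1}$. Then $\nabla f=D\Theta\,(\nabla\tilde f)\circ\Theta$. Since $\bA_r\ge1$, the last two estimates imply
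\[
\frac{\fa_{r'}(\tilde f)}{\|\tilde f\|^2_{\mu_{r'}}}\le\big(1+M^C|\tau|\delta_*\big)\frac{\fa_r(f)}{\|f\|^2_{\mu_r}} .
\]
The map $f\mapsto\tilde f$ is injective and preserves symmetry and momentum. Apply the min-max principle and Lemma \ref{locr}, and then interchange $r$ and $r'$. We obtain
\[
\fa_r|\Omega_r(\delta_*)\sim_{M^C|\tau|\delta_*}\fa_{r'}|\Omega_{r'}(\delta_*).
\]
We pass from $r=1$ to $r=r_0$ in $N^C$ such steps, with $\sum|\tau|=\log(1/r_0)\le M$. At the two ends we use Lemma \ref{locr} and \eqref{AG}.
\end{proof}

\section{Bogoliubov Hamiltonian}\label{s7}

It remains to find the spectrum of $\fg$. In second quantized notation on the $N$-particle space, let
\[
T=\sum_p|p|^2a_p^\dagger a_p,\qquad\cB=\sum_pe_1(p)a_p^\dagger a_p,\qquad\cB'=\cB-T,\qquad N_0=a_0^\dagger a_0 .
\]
These operators commute. The operator $\cB$ is the diagonal Bogoliubov Hamiltonian for $v_1$, restricted to at most $N$ quasiparticles.

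\begin{prop}\label{ideal}
If $C_1$ is large enough, then $\fg\sim_{C\delta_*}\cB$.
\end{prop}

\begin{proof}
Write $\delta=\delta_*$, $D_j=-i\nabla_j$, $\hat p=p/|p|$ and $g_p=e_1(p)/|p|^2-1$. Then $0\le g_p\le C/|p|$, and $g_p=0$ for $|p|\ge2M$. In particular $0\le\cB'\le CLT$. We have
\[
\fg(f)=\langle f,Tf\rangle+\frac1N\sum_{p\ne0}g_p\|J_pf\|^2,\qquad J_p=\sum_je^{-ipx_j}\hat p\cdot D_j .
\]
Let $Q_j$ project particle $j$ onto the orthogonal complement of the constants. Then
\[
J_p=|p|a_0^\dagger a_p+J_p',\qquad J_p'=\sum_jQ_je^{-ipx_j}\hat p\cdot D_j .
\]
The first part gives the operator $\frac{N_0+1}N\cB'$. Since $N-N_0\le L^2T\le\lambda NT$,
\begin{equation}\label{gain}
(1-\lambda T)\cB'\le\frac1N\sum_pg_p|p|^2a_p^\dagger a_0a_0^\dagger a_p\le\cB'.
\end{equation}

In $\frac1N\sum_pg_p\|J_p'f\|^2$, the terms with equal particle indices are $\lesssim\lambda\langle f,Tf\rangle$. With $G$ taken at $r=r_0$, the other terms equal
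\[
\lambda\sum_{i\ne j}\langle D_iQ_jf,\,G(x_i-x_j)D_jQ_if\rangle\le\lambda\sum_{i\ne j}\int|G(x_i-x_j)|\,|D_iQ_jf|^2 .
\]
The Hausdorff--Young inequality gives $\|G\|_{L^d}\lesssim1$. For functions of mean zero, $\|u\|_{2d/(d-1)}\le C\||D|^{1/2}u\|_2$ with $C$ independent of $L$. Applying this in $x_j$, and using $|p|\le Ce_1(p)$, we obtain
\begin{equation}\label{loss}
\frac1N\sum_pg_p\|J_p'f\|^2\lesssim\lambda\langle f,T(1+\cB)f\rangle .
\end{equation}

\emph{Upper bound.} For large $C_1$ we have $M^C\lambda\kappa\le\delta^2$. On the spectral subspace $\cB\le\kappa$, \eqref{gain} and \eqref{loss} therefore give
\[
\fg\le T+(1+\delta)\cB'+\delta^{-1}M^C\lambda T(1+\cB)\le(1+C\delta)\cB .
\]

\emph{Lower bound.} For $0\le m\le M+1$, let $P_m$ project onto $\sqrt T\le\sqrt\kappa+2Mm$. On its range $T\lesssim\kappa$. For $|p|\le2M$, the operator $J_p'$ changes $\sqrt T$ by at most $2M$, while $a_0^\dagger a_p$ lowers $T$ by $|p|^2$. Hence
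\[
\|J_pf\|^2\ge\|P_mJ_pf\|^2\ge(1-\delta)|p|^2\|a_0^\dagger a_pP_mf\|^2-\delta^{-1}\|J_p'P_{m+1}f\|^2 .
\]
By \eqref{gain} and \eqref{loss}, for $m\le M$,
\[
\fg\ge(1-2\delta)(T+\cB'P_m)-\delta\cB'P_{m+1}.
\]
Average these inequalities with weights $2^{-m-1}$, giving the remaining weight to $\fg\ge T$. With $Z=\sum_{m\le M}2^{-m-1}P_m$ we get
\[
\fg\ge(1-2\delta)T+(1-4\delta)\cB'Z-2^{-M}\cB' .
\]
Now $Z\ge(1-2^{-M})P_0$, and $2^{-M}\cB'\le\delta T$. Therefore
\[
\fg\ge(1-5\delta)(T+\cB'P_0)\ge(1-5\delta)\min(\cB,\kappa).
\]
The min-max principle in each momentum sector completes the proof.
\end{proof}

\section{Lower and upper bound}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{transport} and \ref{ideal},
\begin{equation}\label{chain}
\fa_1|\Omega_1(\delta_0)\sim_\theta\cB,\qquad\theta\lesssim(\kappa/\rho)^{1/2}.
\end{equation}
Replacing $v$ by $v_1$ in the first term on the right of \eqref{pot} causes a negligible error, uniformly in $X$. Put
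\[
E_*=\frac N2\hat v(0)-\frac12\sum_p\hat v(p)+\rho c_1 .
\]
For $f\in H_0^1(\Omega_1(\delta_0))$, integration by parts and \eqref{res} give
\begin{equation}\label{gst}
\langle fe^{-\sU_1},H_Nfe^{-\sU_1}\rangle=\fa_1(f)+\big(E_*+\negl\big)\|f\|_{\mu_1}^2 .
\end{equation}
The lowest eigenvalue of $\fa_1|\Omega_1(\delta_0)$ is negligible by \eqref{chain}. That of $(H_N-E_N)|\Omega_1(\delta_0)$ is negligible by Lemma \ref{locH}. Hence $E_N=E_*+\negl$, and \eqref{c1} proves (1).

It now follows from Lemma \ref{locH}, \eqref{gst} and \eqref{chain} that $H_N-E_N\sim_\theta\cB$. A Bogoliubov state of energy at most $2\kappa$ contains at most $CL\kappa\le N$ quasiparticles. Also $e_1(p)=(1+\negl)e_p$. So up to the energy $\kappa$, and up to negligible errors, the nonzero eigenvalues of $\cB$ at momentum $p$ are the $K_\Bog^j(p)$. Both $H_N-E_N$ and $\cB$ have $0$ as a simple eigenvalue, at momentum $0$, so the numberings agree.

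Given $j$ and $p$ as in (2), choose $\kappa=2K+1$, and let $K'$ be the larger of $K_N^j(p)$ and $K_\Bog^j(p)$. Then
\[
\min(\kappa,K')\le e^\theta K+\negl<\kappa,
\]
so $K'\le e^\theta K+\negl$. Since $K'\ge K_\Bog^j(p)\ge(CL)^{-1}$, the negligible term is at most $\rho^{-1/2}K'$. Thus $K'-K\lesssim(\kappa/\rho)^{1/2}K$, which is (2).
\end{proof}

\appendix
\section{Proof of Corollary \ref{coro}}

Choose $c$ so small that the factor $(\log N)^C$ in Theorem \ref{main} is at most $\frac12\rho^{\epsilon/6}$.

(1) The triangle inequality gives $K_\Bog^1(p)\ge c_{\rm cr}|p|$. If $K_N^1(p)\le\rho^{1-\epsilon}$, then Theorem \ref{main} gives $K_N^1(p)\ge(1-\rho^{-\epsilon/3})K_\Bog^1(p)$.

(2) The smallest of all $K_\Bog^j(p)$ is $\min_{p\ne0}e_p$, which is bounded uniformly in $L\ge1$. At bounded energies the relative error in Theorem \ref{main} is $O(\rho^{-1/3})$, which proves the first claim. Since $e_p\ge c_{\rm cr}|p|$, the minimum is attained at $|p|=O(1/L)$. There $e_p=(1+o(1))\sqrt{2\hat v(0)}\,|p|$ as $L\to\infty$. \qed

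\end{document}
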